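\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{definition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{conj}[subsection]{Conjecture}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection\alph{equation}}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OS}{\mathcal{O}_S}
\newcommand{\Kb}{\overline{K}}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\avg}{\operatorname*{avg}}

\title[Thue--Mahler equations with many primes]
{Counting solutions of Thue--Mahler equations with many primes}
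\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
By a theorem of Evertse \cite{Ev97}, an irreducible Thue--Mahler equation of degree $d\ge 3$ over a ring of $S$-integers with $|S|=s$ has at most $(5\cdot 10^6d)^s$ solutions. We prove the bound $d^{C(1+s/d)}$ with $C$ absolute. Thus the base of the exponential in $s$ tends to $1$ as the degree grows, and the number of solutions is polynomial in $d$ whenever $s\le d$. For the $S$-unit equation we lower the base from $45$ to $4$. Both results rest on a form of Roth's theorem in which the heights of the large solutions lie in $O(s\log s)$ intervals, instead of exponentially many. All results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

Work of Mahler \cite{Ma33} showed that a binary form of degree $d\ge3$ with distinct roots takes $S$-unit values at only finitely many points of the projective line. Evertse \cite{Ev84} bounded the number of these points independently of the coefficients of the form. For irreducible forms over a number field and a set $S$ of $s$ places, Bombieri \cite{Bo} obtained the bound $(12d)^{12s}$ when $d\ge 6$. Evertse \cite{Ev97} improved this to $(5\cdot10^6d)^s$, which to our knowledge has remained the best general bound. For the unit equation $ax+by=1$ over a field of degree $n$, Evertse's bound $3\cdot 7^n\cdot 49^s$ of 1984 was lowered to $(3.1+5\cdot 3.4^n)\,45^s$ by Hirata-Kohno--Kawashima--Po\"els--Washio \cite{HKPW}.\footnote{Beukers--Schlickewei \cite{BS96} bound the number of solutions of $x+y=1$ in an arbitrary group of pairs of rank $r$ by $256^{r+1}$. We treat only groups of $S$-units.}

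The dependence on $s$ in these bounds is thought to be far from the truth. The known examples, which begin with Erd\H{o}s--Stewart--Tijdeman \cite{EST}, have subexponentially many solutions. Moreover they get weaker as the degree grows, while the upper bounds get larger. In this article we show that a large degree does make the count smaller: the base of the exponential can be taken to be $1+O(d^{-1}\log d)$. We also reduce the base for cubic forms and for the unit equation to $4$.

The exponential in the earlier bounds comes from a reduction which goes back to Mahler. One sorts the solutions into \emph{approximation classes}. A class records, for each place of $S$, which root a solution is close to, and what share of the total approximation is due to that place. The classes are then used twice. A gap principle separates the heights of solutions in one class, and a theorem of Thue--Siegel--Roth type shows that the heights in one class occupy few scales. In the quantitative forms of Roth's theorem known to us, such as \cite{BP, Co} and the interval result of Evertse--Ferretti \cite{EF}, passing to many places costs a factor exponential in $s$.

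The main observation of this article is that Roth's method does not need the classes. Given about $s\log s$ solutions of widely separated heights, we build an auxiliary polynomial for these particular solutions. At each place it vanishes to high order at the tuple of roots which they happen to approach, with weights read off from the solutions themselves. There are only $s$ such tuples, and Hoeffding's inequality shows that each one costs a small fraction of the coefficients. The use of probabilistic estimates in this construction is familiar from Wirsing \cite{Wi}, Faltings--W\"ustholz \cite{FW} and Evertse--Ferretti \cite{EF}. What we add is to let the weights vary with the solution as well as with the place.

It remains to count solutions of comparable height, and for this much coarser information suffices. We record the position of a solution at only a proportion $O(1/d)$ of the places. The closest precedent is Stewart's theorem \cite{St} that for a Thue equation $F(x,y)=b$ with fixed right hand side, only the primes in a divisor of $b$ of size about $|b|^{2/d}$ need be paid for. In our setting the right hand side varies, the field is arbitrary, and the roots may be clustered in any way at any place. The places we do not record could then cancel the gain from those we do. We control them by comparing $d$ solutions at a time through a Cauchy determinant, in the spirit of the estimates of Mahler \cite{Ma64} and Baker \cite{Ba}. For cubic forms we use a packing argument in a product of tripods instead.

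We do not obtain a subexponential bound in fixed degree, and the conjecture of Erd\H{o}s--Stewart--Tijdeman recalled below is not proved here. As reported in \cite{Th}, a recent preprint of Goel deduces subexponential bounds in fixed degree from an effective truncated Vojta inequality. We use no input of $abc$ type.

\section{Conjectures and theorems}

\subsection{The equations}
Let $K$ be a number field of degree $n$. Let $S$ be a finite set of places of $K$ containing the archimedean ones, let $s=|S|$, and let $\OS$ be the ring of $S$-integers. For a nonzero binary form $F\in\OS[X,Y]$, let $\nu(F)$ be the number of points of $\PP^1(K)$ which have a representative $(x,y)\in\OS^2$ with
\begin{equation}\label{TM}
F(x,y)\in\OS^*.
\end{equation}
For $a,b\in K^*$, let $\nu(a,b)$ be the number of solutions of
\begin{equation}\label{UE}
ax+by=1,\qquad x,y\in\OS^*.
\end{equation}
The letter $C$ and the constants implied by $O(\cdot)$ are absolute and effectively computable. In proofs, the value of $C$ may change from line to line.

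\begin{conj}[Erd\H{o}s--Stewart--Tijdeman \cite{EST}]\label{conjEST}
Let $K=\QQ$ and $\eta>0$. For $s$ large in terms of $\eta$, we have $\nu(1,1)\le\exp(s^{2/3+\eta})$.
\end{conj}

Konyagin--Soundararajan \cite{KS} constructed sets $S$ for which $\nu(1,1)\ge\exp(s^{2-\sqrt2-\eta})$. For the Thue--Mahler equation in a fixed degree $d$, the examples of \cite{EST} have $\exp(s^{1/d+o(1)})$ solutions.

\begin{thm}[Arbitrary degree]\label{main}
If $F$ has exactly $d\ge3$ distinct zeros in $\PP^1(\Kb)$, then
\[
\nu(F)\le d^{\,C(1+s/d)}.
\]
\end{thm}

\subsection{Remark}
The constant depends neither on $K$ nor on $F$, and $F$ may be reducible. For $s\le d$ the theorem gives $\nu(F)\le d^{2C}$. This is best possible up to the value of $C$, since the forms $X^d+a\prod_{j=1}^d(jX-Y)$ of Bombieri--Schmidt \cite{BS87} take the value $1$ at $d$ points. The bound is $d^C e^{o(s)}$ along any sequence in which $d\to\infty$, however slowly. We have not tried to make $C$ small, so the improvement on \cite{Ev97} is for large $d$ and $s$.

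\begin{cor}\label{primes}
Let $f\in\ZZ[X]$ have exactly $d\ge3$ distinct roots, and let $A\subset\ZZ$ be a finite nonempty set containing none of them. With $C$ as in theorem \ref{main}, the number of primes dividing $\prod_{a\in A}f(a)$ is at least
\[
\frac{d\log|A|}{C\log d}-d-1 .
\]
\end{cor}

Taking $f=\prod_{b\in B}(X+b)$, we gain a factor of order $|B|/\log|B|$ over the lower bound of order $\log|A|$ of Gy\H{o}ry--Stewart--Tijdeman \cite{GST}, as soon as $|A|\ge|B|^{4C}$.

\begin{thm}[Degree three]\label{cubic}
For all $a,b\in K^*$, and for every $F$ with exactly three distinct zeros in $\PP^1(\Kb)$, the numbers $\nu(a,b)$ and $\nu(F)$ are at most
\[
C^n\,s^2(\log 2s)^2\,4^s .
\]
\end{thm}

\subsection{Heights}\label{heights}
For each place $v$ of $K$, let $|\cdot|_v$ be the absolute value on $\Kb_v$ which extends the usual real or $p$-adic absolute value of $\QQ$, and fix an embedding $\Kb\subset\Kb_v$. Put $\mu_v=[K_v:\QQ_v]/n$. Put $\ep_v=1$ if $v$ is archimedean and $\ep_v=0$ otherwise, so that $\sum_v\mu_v\ep_v=1$. The product formula reads $\sum_v\mu_v\log|a|_v=0$ for $a\in K^*$.

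Let $h$ be the absolute logarithmic Weil height. If $(\be_i)$ is a finite family in $\Kb$ which is permuted by $\operatorname{Gal}(\Kb/K)$, then
\begin{equation}\label{family}
\sum_i h(\be_i)=\sum_v\mu_v\sum_i\log^+|\be_i|_v .
\end{equation}
We write $\lambda_v(z,\be)=\log^+\big(1/|z-\be|_v\big)$.

\begin{thm}[Roth's theorem for many places]\label{roth}
Let $B\subset\Kb$ be a finite nonempty Galois-stable set, and let $0<\delta\le1$. Put
\begin{gather*}
N=[K(B):K],\qquad H=1+\sum_{\be\in B}h(\be),\\
m=\big\lceil100\,\delta^{-2}s\log(2sN)\big\rceil,\qquad \omega=400\,m^2/\delta .
\end{gather*}
Then the heights of the elements $z\in K\setminus B$ which satisfy $h(z)\ge\omega^{m+1}H$ and
\begin{equation}\label{rothineq}
\sum_{v\in S}\mu_v\max_{\be\in B}\lambda_v(z,\be)\ge(2+\delta)\,h(z)
\end{equation}
lie in a union of at most $m-1$ intervals of the form $[t,\omega t)$.
\end{thm}

\subsection{Remark}
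The dependence of $m$ on $s$ is optimal up to the logarithm. Take $K=\QQ$ and $B=\{0,\frac12,1\}$. By Chen's theorem \cite{Ch} there are infinitely many primes $p$ such that $p+2$ has at most two prime factors. The number $z=2/(2-p)$ is close to $0$ at infinity, to $1$ at $p$, and to $\frac12$ at the primes dividing $p+2$. These places contribute $3h(z)-O(1)$ to the left side of \eqref{rothineq}. So with $s\le3k+1$ one can have $k$ solutions whose heights are as large and as far apart as one wishes.

\section{Setup}

\subsection{Integral sets}\label{integral}
Let $D\subset\Kb$ be a Galois-stable set of $d\ge3$ elements, which we call \emph{roots}. We say that a set $\Sigma\subset K\setminus D$ is \emph{integral} if, for every $x\in\Sigma$ and every $v\notin S$, the distance $|x-\al|_v$ is the same for all $\al\in D$.

\begin{lem}\label{reduce}
Let $F$ have exactly $d\geq 3$ distinct zeros, and suppose $\nu(F)>0$. Then there are a set $D$ of $d$ roots and an integral set with $\nu(F)-1$ elements. The same holds for $\nu(a,b)$, with $d=3$.
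\end{lem}

\begin{proof}
Let $v\notin S$. By Gauss's lemma $F=c\prod L_i$ over $\Kb_v$, where $|c|_v\le1$ and the largest coefficient of each linear form $L_i$ has absolute value $1$. If $\bx$ solves \eqref{TM}, then all $|L_i(\bx)|_v$ are at most $1$ and $|F(\bx)|_v=1$, so all are equal to $1$. For \eqref{UE} the same conclusion holds for the forms $X$, $Y$, $aX+bY$, and distinct solutions give distinct points of $\PP^1(K)$.

In both cases, fix a solution $\bx_0$ and choose a $K$-rational coordinate on $\PP^1$ in which it is the point $\infty$. Let $D$ be the set of zeros of the $L_i$. If another solution $\bx$ has coordinate $x$, and $L_i,L_j$ vanish at $\al,\al'$, then
\[
\frac{x-\al}{x-\al'}=\frac{L_i(\bx)L_j(\bx_0)}{L_j(\bx)L_i(\bx_0)}
\]
has absolute value $1$ at $v$.
\end{proof}

It is therefore enough to bound the size of a \emph{finite} integral set. We fix $D$ and such a set $\Sigma$ for the rest of the article, except in \S\ref{secroth}.

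\subsection{Local distances}\label{distances}
For each place $v$ we choose a closed disc in $\Kb_v$ whose center $a_v$ is a root, and we denote its radius by $\kappa_v$. For $v\notin S$ we take the smallest such disc containing all the roots. For $v\in S$ we take one of least radius among those containing more than $d/2$ roots. In both cases $\kappa_v$ is the distance between two distinct roots. For $y,y'\in\Kb_v$ put
\begin{gather*}
\phi_v(y)=\log\big\|(|y-a_v|_v,\kappa_v)\big\|-\tfrac12\log\kappa_v,\\
\ell_v(y,y')=\phi_v(y)+\phi_v(y')-\log|y-y'|_v ,
\end{gather*}
where $\|\cdot\|$ is the Euclidean norm if $v$ is archimedean and the maximum norm otherwise. We set $\ell_v(y,y)=\infty$. Then $e^{-\ell_v}$ is the chordal distance in an affine coordinate $\tilde y$ which takes our disc to the unit disc. In particular $\ell_v\ge0$ and
\begin{equation}\label{triangle}
\ell_v(y,y'')\ge\min\{\ell_v(y,y'),\ell_v(y',y'')\}-\ep_v\log2 .
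\end{equation}
If $v\notin S$ and $x\in\Sigma$, the common value of the $|x-\al|_v$ is at least $\kappa_v$. Hence
\begin{equation}\label{outside}
\ell_v(x,\al)=0\qquad(v\notin S,\ x\in\Sigma,\ \al\in D).
\end{equation}

\begin{lem}\label{balanced}
Let $v\in S$ and $y\in\Kb_v$. At most $d/2$ roots $\al$ satisfy $\ell_v(y,\al)>\ep_v\log8$.
\end{lem}

\begin{proof}
Suppose the set $A$ of such roots has more than $d/2$ elements. Then it contains a root $\al_0$ with $|\tilde\al_0|_v\le1$. Let $\al\in A$ and $t=|\tilde\al-\tilde\al_0|_v$. If $v$ is finite, the chordal distance from $\al$ to $\al_0$ is less than $1$, which forces $t<1$. If $v$ is archimedean, it is less than $\frac14$, so $t<\frac14\sqrt2(\sqrt2+t)$, and again $t<1$. Thus $A$ lies in a disc with center $\al_0$ and radius less than $\kappa_v$, contrary to the choice of $\kappa_v$.
\end{proof}

\subsection{Depth and size}\label{size}
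For $x\in\Sigma$ define
\[
u_v(x)=\avg_{\al\in D}\ell_v(x,\al),\qquad
\rho_v(x)=\max_{\al\in D}\ell_v(x,\al),
\]
\[
\si_v(x)=\max\{\rho_v(x),\ \ep_v(48+\log d)\},
\]
where $\avg$ denotes the arithmetic mean. By \eqref{outside} all three vanish for $v\notin S$. We write $u(x)=\sum_v\mu_vu_v(x)$, and similarly $\rho(x)$ and $\si(x)$. We call $\rho_v(x)$ the \emph{depth} of $x$ at $v$, and $\si(x)$ its \emph{size}. Then
\begin{equation}\label{compare}
u\le\rho\le du,\qquad \max\{\rho,\,48+\log d\}\le\si\le\rho+48+\log d .
\end{equation}
A \emph{window} is a set of the form $\{x\in\Sigma: R\le\si(x)<2R\}$ with $R>0$.

Let $e_v\ge0$ be the mean of $\ell_v(\al,\al')$ over the ordered pairs of distinct roots. It vanishes for almost all $v$, and we put $\Theta=\sum_v\mu_ve_v\ge 0$. For distinct $x,x'\in\Sigma$ put
\[
g_v(x,x')=u_v(x)+u_v(x')-\ell_v(x,x')-e_v .
\]
The next proposition is the usual gap principle, a genus zero relative of Mumford's \cite{Mu}, written so as to have no error term.

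\begin{prop}\label{gap}
For distinct $x,x'\in\Sigma$ we have
\[
\sum_v\mu_v\ell_v(x,x')=u(x)+u(x')-\Theta
\qquad\text{and}\qquad
\sum_{v\in S}\mu_vg_v(x,x')\ge0 .
\]
\end{prop}

\begin{proof}
Let $f=\prod_{\al\in D}(X-\al)\in K[X]$. The terms $\phi_v$ cancel in $g_v$, leaving
\[
g_v(x,x')=\log|x-x'|_v-\frac{\log|f(x)f(x')|_v}{d}+\frac{\log|\operatorname{disc}f|_v}{d(d-1)} .
\]
So $\sum_v\mu_vg_v(x,x')=0$ by the product formula, which is the first claim. For $v\notin S$ we have $g_v=-\ell_v-e_v\le0$, and the second claim follows.
\end{proof}

\section{Roth's theorem for many places}\label{secroth}

In this section we prove theorem \ref{roth}.

\subsection{Results used}\label{used}
For a nonzero vector of algebraic numbers, or a polynomial regarded as its vector of coefficients, let $h$ denote the projective height. Let $h_2$ be its variant with Euclidean norms at the archimedean places. For a vector with $M$ entries, $h\le h_2\le h+\frac12\log M$. For a polynomial $P$ in $m$ variables and a multi-index $\bi$, we write $P_{\bi}=\partial^{\bi}P/\bi!$. We need three known results.

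\smallskip
\emph{Siegel's lemma} (Bombieri--Vaaler \cite{BV}; see \cite[Theorem 2.9.19]{BG}). Consider $E$ nonzero homogeneous linear equations in $M$ unknowns, with coefficients in an extension of $K$ of degree $N$. Suppose that $2NE\le M$ and that each equation has $h_2\le A$, where $A\geq 0$. Then there is a nonzero solution in $K^M$ of height at most $A+c_K$, where $c_K$ depends only on $K$.

\smallskip
\emph{Roth's lemma} (Evertse \cite[Theorem 3]{Ev95}, in affine coordinates). Let $m\ge2$ and $0<\theta\le m$. Let $r_1,\dots,r_m$ be positive integers with sum $q$. Let $P\in\overline\QQ[X_1,\dots,X_m]$ be nonzero and of degree at most $r_j$ in $X_j$, and let $z_1,\dots,z_m\in\overline\QQ$. Suppose that
\[
\frac{r_j}{r_{j+1}}\ge\frac{2m^3}{\theta}\quad(j<m),\qquad
r_jh(z_j)>\Big(\frac{3m^3}{\theta}\Big)^m\big(q+h_2(P)\big)\quad(j\le m).
\]
Then $P_{\bk}(z_1,\dots,z_m)\ne0$ for some $\bk$ with $\sum_jk_j/r_j<\theta$.

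\smallskip
\emph{Hoeffding's inequality} \cite{Ho}. Let $Y_1,\dots,Y_m$ be independent random variables in $[0,1]$ with mean $\frac12$. Let $c\in\mathbb{R}^m$ have Euclidean norm $\|c\|$, and let $L>0$. Then $\sum_jc_j(Y_j-\frac12)<-L\|c\|$ with probability at most $e^{-2L^2}$.

\subsection{The weights}
Suppose the theorem is false. Choosing solutions greedily by height, we find solutions $z_1,\dots,z_m$ of \eqref{rothineq} whose heights $h_j$ satisfy
\[
h_1\ge\omega^{m+1}H,\qquad h_{j+1}\ge\omega h_j .
\]
For each $v\in S$ and each $j$, choose $\be_{v,j}\in B$ and a real number $c_{v,j}\ge0$ such that
\begin{equation}\label{weights}
\mu_v\lambda_v(z_j,\be_{v,j})\ge c_{v,j}h_j,\qquad\sum_{v\in S}c_{v,j}=2+\delta .
\end{equation}
Write $\be_v=(\be_{v,j})_j$ and $c_v=(c_{v,j})_j$, and put $L=(\frac12\log2sN)^{1/2}$. For each $j$ we have $\sum_vc_{v,j}^2\le9$. So the Cauchy--Schwarz inequality and the definition of $m$ give
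\begin{equation}\label{deviation}
L\sum_{v\in S}\|c_v\|\le3L\sqrt{sm}\le\frac{3\,\delta m}{\sqrt{200}}<0.22\,\delta m .
\end{equation}

\subsection{The auxiliary polynomial}
Let $T$ be a real parameter, large in terms of all the data so far. Put $r_j=\lfloor T/h_j\rfloor$, $q=\sum_jr_j$ and $M=\prod_j(r_j+1)\le2^q$. Then
\begin{equation}\label{degrees}
\frac{r_j}{r_{j+1}}\ge\frac\omega2,\qquad T-h_m\le r_jh_j\le T,\qquad qH\le\frac{2TH}{h_1}\le\frac{2T}{\omega^{m+1}} .
\end{equation}
For $v\in S$, let $I_v$ be the set of multi-indices $\bi$ with $0\le i_j\le r_j$ and
\[
\sum_jc_{v,j}\frac{i_j}{r_j}<\frac12\sum_jc_{v,j}-L\|c_v\| .
\]
By Hoeffding's inequality, $|I_v|\le M/(2sN)$. Consider the equations
\[
P_{\bi}(\be_v)=0\qquad(v\in S,\ \bi\in I_v)
\]
in the $M$ coefficients of a polynomial $P$ of degree at most $r_j$ in $X_j$. There are at most $M/(2N)$ of them, and they are defined over $K(B)$. Their coefficients have the form $\prod_j\binom{l_j}{i_j}\be_{v,j}^{\,l_j-i_j}$ with $l_j\le r_j$. So each equation has $h_2\le q(H-1)+\frac32q\log2\le2qH$. By Siegel's lemma, for large $T$ there is a nonzero solution $P\in K[X_1,\dots,X_m]$ with
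\[
h(P)\le3qH,\qquad h_2(P)\le4qH .
\]

We apply Roth's lemma with $\theta=\delta m/100$. We have $2m^3/\theta=\omega/2$ and $3m^3/\theta<\omega$. By \eqref{degrees},
\[
\omega^m\big(q+h_2(P)\big)\le10T/\omega<r_jh_j .
\]
So there is a multi-index $\bk$ with $\sum_jk_j/r_j<\delta m/100$ such that
\[
\xi=P_{\bk}(z_1,\dots,z_m)\in K^* .
\]

\subsection{Local estimates}
Let $|P|_v$ be the largest absolute value of a coefficient of $P$. For all $v$, all $\bi$ and all $y\in\Kb_v^m$,
\begin{equation}\label{trivial}
\log|P_{\bi}(y)|_v\le\log|P|_v+\ep_vq\log4+\sum_jr_j\log^+|y_j|_v .
\end{equation}
For $v\notin S$ we bound $|\xi|_v$ by \eqref{trivial}. For $v\in S$ we expand about $\be_v$:
\[
\xi=\sum_{\bi\ge\bk,\ \bi\notin I_v}\binom{\bi}{\bk}P_{\bi}(\be_v)\prod_j(z_j-\be_{v,j})^{i_j-k_j}.
\]
We bound $P_{\bi}(\be_v)$ by \eqref{trivial}, and we use
\[
\log|z-\be|_v\le\log^+|z|_v+\log^+|\be|_v+\ep_v\log2-\lambda_v(z,\be).
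\]
The number of terms and the binomial coefficients are each at most $2^q$. Since $5\log2<4$, we get
\begin{align*}
\log|\xi|_v\le{}&\log|P|_v+4\ep_vq+\sum_jr_j\log^+|z_j|_v+2q\max_{\be\in B}\log^+|\be|_v\\
&-\min_{\bi\ge\bk,\ \bi\notin I_v}\ \sum_j(i_j-k_j)\lambda_v(z_j,\be_{v,j}).
\end{align*}
By \eqref{weights}, \eqref{degrees} and the definition of $I_v$, this minimum multiplied by $\mu_v$ is at least $(T-h_m)\Lambda_v$, where
\[
\Lambda_v=\frac12\sum_jc_{v,j}-L\|c_v\|-\sum_jc_{v,j}\frac{k_j}{r_j}.
\]

\subsection{The product formula}
By \eqref{weights} and \eqref{deviation},
\[
\sum_{v\in S}\Lambda_v\ge\Big(1+\frac\delta2\Big)m-0.22\,\delta m-0.03\,\delta m=m+\frac{\delta m}4 .
\]
By \eqref{family}, $\sum_v\mu_v\max_\be\log^+|\be|_v\le H$. Summing the local estimates with the weights $\mu_v$, we find
\[
0\le9qH+mT-(T-h_m)\Big(m+\frac{\delta m}4\Big).
\]
But $9qH\le\delta T/10$ by \eqref{degrees}, so this fails for large $T$. Theorem \ref{roth} is proved. \qed

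\section{Counting windows}

We return to the integral set $\Sigma$. Theorem \ref{roth} applies only above a threshold that depends on the heights of the roots. To make the count independent of these heights, we use a coordinate determined by the three smallest elements of $\Sigma$.

\begin{prop}\label{windows}
The set $\Sigma$ is a union of $O\big(sd(\log2sd)^2\big)$ windows.
\end{prop}

The proof occupies the rest of this section.

\subsection{Change of coordinate}
We may assume $|\Sigma|>3$. Let $x_1,x_2,x_3$ be three elements of smallest size, let $R_0$ be the largest of their sizes, and let $\Sigma'=\Sigma\setminus\{x_1,x_2,x_3\}$. Then $u(x_i)\le R_0$ and $R_0\ge48+\log d$. Put
\[
z(y)=\frac{(y-x_1)(x_2-x_3)}{(y-x_3)(x_1-x_2)},\qquad B=z(D),
\]
and let $N$ and $H$ be as in theorem \ref{roth}. For $y\in\Sigma'\cup D$ and every $v$,
\[
\log|z(y)|_v=\ell_v(y,x_3)+\ell_v(x_1,x_2)-\ell_v(y,x_1)-\ell_v(x_2,x_3).
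\]
It follows that
\begin{align}
\log^+|z(y)|_v&\le\ell_v(y,x_3)+\ell_v(x_1,x_2),\label{upper}\\
\log^+|z(y)|_v&\ge\ell_v(y,x_3)-\ell_v(x_1,x_3)-\ell_v(x_2,x_3)-\ep_v\log2 .\label{lower}
\end{align}
To see \eqref{lower}, note that by \eqref{triangle} one of $\ell_v(y,x_3)$ and $\ell_v(y,x_1)$ is at most $\ell_v(x_1,x_3)+\ep_v\log2$. In the first case the right side of \eqref{lower} is at most $0$. In the second it is at most $\log|z(y)|_v$.

Now sum over $v$, using proposition \ref{gap}. Taking $y\in D$ in \eqref{upper} and applying \eqref{family}, we get
\[
H\le1+d\big(u(x_1)+u(x_2)+u(x_3)\big)\le4dR_0 .
\]
Taking $y=x\in\Sigma'$ in \eqref{upper} and \eqref{lower}, we get
\begin{equation}\label{weil}
|h(z(x))-u(x)|\le4R_0 .
\end{equation}

\subsection{The approximation}
Let $x\in\Sigma'$ and $z=z(x)$. Put
\[
E_v=\sum_{\be\ne\be'}\big(\lambda_v(\be,\be')+\ep_v\log2\big),
\]
the sum being over ordered pairs in $B$.

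Suppose $v\notin S$. The difference $z-z(\al)$ equals $(x-\al)/(x_3-\al)$ times a factor independent of $\al$. So $|z-\be|_v$ is the same for all $\be\in B$, and is therefore at least $|\be-\be'|_v$. Hence $\sum_\be\lambda_v(z,\be)\le E_v$.

Suppose $v\in S$, and let $\be_0\in B$ be nearest to $z$. Then $|\be-\be_0|_v\le2^{\ep_v}|z-\be|_v$ for all $\be$. Hence $\sum_\be\lambda_v(z,\be)\le\max_\be\lambda_v(z,\be)+E_v$.

By \eqref{family} we have
\begin{gather*}
\sum_v\mu_v\sum_\be\lambda_v(z,\be)=\sum_\be h(z-\be)\ge dh(z)-H-d\log2,\\
\sum_v\mu_vE_v\le2(d-1)H+2d(d-1)\log2 .
\end{gather*}
Combining these estimates,
\[
\sum_{v\in S}\mu_v\max_\be\lambda_v(z,\be)\ge dh(z)-3d^2H .
\]
Since $d\ge3$, the inequality \eqref{rothineq} holds with $\delta=\frac12$ whenever $h(z)\ge6d^2H$.

\subsection{The count}
Let $m$ and $\omega$ be as in theorem \ref{roth} for $\delta=\frac12$, and put $h_0=24d^3\omega^{m+1}R_0$. This is at least as large as each of $6d^2H$, $\omega^{m+1}H$ and $8R_0$. Let $x\in\Sigma'$. By \eqref{compare} and \eqref{weil},
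\[
h(z(x))-4R_0\le\si(x)\le d\big(h(z(x))+4R_0\big)+R_0 .
\]
If $h(z(x))<h_0$, then $R_0\le\si(x)\le2dh_0$. These elements lie in $O(m\log d\omega)$ windows.

If $h(z(x))\ge h_0$, then $\frac12h(z(x))\le\si(x)\le2dh(z(x))$. By theorem \ref{roth}, $\si(x)$ then lies in one of $m-1$ intervals $[t/2,\,2d\omega t)$. These elements also lie in $O(m\log d\omega)$ windows.

Three more windows cover $x_1,x_2,x_3$. Finally $N\le d!$, so $m=O(sd\log2sd)$ and $\log d\omega=O(\log2sd)$. Proposition \ref{windows} follows. \qed

\section{One window in arbitrary degree}

We need two local bounds for $g_v$. The first shows that $g_v$ is very negative for two elements in the same position at $v$. The second shows that, on average over $d$ elements, $g_v$ is never more than slightly positive. We write $t^+=\max\{t,0\}$.

\begin{lem}\label{close}
Let $v\in S$, $y\in\Kb_v$ and $t\ge0$. Let $x,x'\in\Sigma$ be distinct, with $\ell_v(x,y)\ge t$ and $\ell_v(x',y)\ge t$. Then
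\[
g_v(x,x')\le-\frac t6+(\rho_v(x)-t)^++(\rho_v(x')-t)^++4\ep_v .
\]
\end{lem}

\begin{proof}
Put $t_\al=\min\{\ell_v(y,\al),t\}$. By \eqref{triangle},
\begin{align*}
\ell_v(x,x')&\ge t-\ep_v\log2,\\
\ell_v(\al,\al')&\ge\min\{t_\al,t_{\al'}\}-\ep_v\log2,\\
\min\{\ell_v(x,\al),t\}&\le t_\al+\ep_v\log2 .
\end{align*}
The last line gives $u_v(x)\le\avg_\al t_\al+\ep_v\log2+(\rho_v(x)-t)^+$, and likewise for $x'$. Since $t_\al+t_{\al'}-\min\{t_\al,t_{\al'}\}=\max\{t_\al,t_{\al'}\}$, we obtain
\begin{align*}
g_v(x,x')\le{}&-t+\avg_{\al\ne\al'}\max\{t_\al,t_{\al'}\}\\
&+(\rho_v(x)-t)^++(\rho_v(x')-t)^++4\ep_v\log2 .
\end{align*}
By lemma \ref{balanced}, at least $k=\lceil d/2\rceil$ roots have $t_\al\le\ep_v\log8$. For $d\ge3$ we have $k(k-1)\ge d(d-1)/6$. So the mean above is at most $\frac56t+\frac16\ep_v\log8$. Finally $4\log2+\frac16\log8<4$.
\end{proof}

\begin{lem}\label{cauchy}
Let $v\in S$, and let $x_1,\dots,x_d\in\Sigma$ be distinct. Then
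\[
\sum_{j<j'}g_v(x_j,x_{j'})\le2\sum_j\si_v(x_j).
\]
\end{lem}

\begin{proof}
Write $D=\{\al_1,\dots,\al_d\}$, and consider Cauchy's determinant
\[
\Delta=\det\Big(\frac1{x_j-\al_i}\Big)
=\pm\frac{\prod_{j<j'}(x_j-x_{j'})\prod_{i<i'}(\al_i-\al_{i'})}{\prod_{i,j}(x_j-\al_i)} .
\]
Put $\Phi=\sum_j\phi_v(x_j)+\sum_i\phi_v(\al_i)$. The product expression gives
\begin{align*}
\log|\Delta|_v+\Phi&=d\sum_ju_v(x_j)-\sum_{j<j'}\ell_v(x_j,x_{j'})-\binom d2e_v\\
&=\sum_{j<j'}g_v(x_j,x_{j'})+\sum_ju_v(x_j).
\end{align*}
Expanding the determinant as a sum over permutations gives
\[
\log|\Delta|_v+\Phi\le\sum_j\rho_v(x_j)+\ep_v\log d! .
\]
The lemma follows, since $u_v\ge0$, $\rho_v\le\si_v$ and $\ep_v\log d\le\si_v$.
\end{proof}

\begin{prop}\label{onewindow}
A window has at most $d\,(Cd^4)^{1+300s/d}$ elements.
\end{prop}

\begin{proof}
Let the window be $R\le\si(x)<2R$. Put
\[
k=\min\{s,\lceil300s/d\rceil\},\qquad\eta=\frac R{60s}.
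\]
Note that $s/d\le k\le1+300s/d$.

For each $v\in S$ we choose a set $Y_v\subset\Kb_v$ of $O(d^2)$ points such that every $x\in\Sigma$ has $\ell_v(x,y)\ge\si_v(x)$ for some $y\in Y_v$. For finite $v$ we take $Y_v=D$. For archimedean $v$ we add to $D$ a set which is $(e^{-48}/d)$-dense for the chordal distance.

To each $x$ in the window we attach a \emph{label}, consisting of
\begin{enumerate}
\item a set $S'\subset S$ of $k$ places at which $\mu_v\si_v(x)$ is largest,
\item the integers $b_v=\lfloor\mu_v\si_v(x)/\eta\rfloor$ for $v\in S'$,
\item points $y_v\in Y_v$ with $\ell_v(x,y_v)\ge\si_v(x)$ for $v\in S'$.
\end{enumerate}
We have $\sum_{v\in S'}b_v\le120s$. So the number of labels is at most
\[
\binom sk\binom{120s+k}k(Cd^2)^k\le\Big(\frac{es}k\cdot\frac{121es}k\cdot Cd^2\Big)^k\le(Cd^4)^k .
\]
It remains to show that fewer than $d$ elements share a label.

Suppose that $x_1,\dots,x_d$ are distinct and share a label, and let $x,x'$ be two of them. For $v\in S'$ we apply lemma \ref{close} with $y=y_v$ and $t=b_v\eta/\mu_v$. Both $\mu_v(\rho_v(x)-t)^+$ and $\mu_v(\rho_v(x')-t)^+$ are at most $\eta$. Also $4\mu_v\ep_v\le\mu_v\si_v(x)/12\le(b_v+1)\eta/12$. Hence
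\[
\mu_vg_v(x,x')\le-\frac{(b_v+1)\eta}{12}+\frac{13\eta}6 .
\]
By the choice of $S'$ we have $\sum_{v\in S'}(b_v+1)\eta\ge kR/s$. Therefore
\begin{equation}\label{gain}
\sum_{v\in S'}\mu_vg_v(x,x')\le-\frac{kR}{12s}+\frac{13kR}{360s}\le-\frac{kR}{24s}.
\end{equation}
If $k=s$, this contradicts proposition \ref{gap}. Otherwise $k\ge300s/d$, and the right side of \eqref{gain} is less than $-12R/d$. At the remaining places, lemma \ref{cauchy} gives
\[
\avg_{j<j'}\sum_{v\in S\setminus S'}\mu_vg_v(x_j,x_{j'})\le\binom d2^{-1}\cdot2\cdot d\cdot2R=\frac{8R}{d-1}\le\frac{12R}d .
\]
So $\sum_{v\in S}\mu_vg_v(x_j,x_{j'})<0$ for some pair $j<j'$. This again contradicts proposition \ref{gap}.
\end{proof}

\section{One window in degree three}

\subsection{Tripods}
Let $\TT$ be the metric tree formed by three half-lines, its \emph{legs}, glued at their origin. We give $\TT^s$ the distance $\dist(y,y')=\sum_v\dist(y_v,y'_v)$, and we write $|y|$ for the distance from the origin. We give $\TT$ its length measure, and $\TT^s$ the product measure $dy$. The set $\{|y|\le r\}$ has volume $(3r)^s/s!$.

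\begin{lem}\label{packing}
Let $R>0$, and let $\mathcal C$ be a set of points $\tau\in\TT^s$ with $R\le|\tau|<2R$. Suppose that $\dist(\tau,\tau')\ge\frac13(|\tau|+|\tau'|)$ for all distinct $\tau,\tau'\in\mathcal C$. Then $|\mathcal C|\le3s\,4^s$.
\end{lem}

\begin{proof}
The balls $U(\tau)=\{y:\dist(\tau,y)<|\tau|/3\}$ are disjoint, and they lie in the shell $2R/3\le|y|\le8R/3$. For the measure $\pi=|y|^{-s}dy$, the shell has mass $3^s\log4/(s-1)!$. Since $\frac32\log4<3$, it suffices to prove that
\begin{equation}\label{ball}
\pi(U(\tau))\ge\frac2{3s}\cdot\frac{(3/4)^s}{(s-1)!}.
\end{equation}

Fix a coordinate $v$, and define a function on $\TT$ by
\[
\varphi_v(y_v)=3\dist(\tau_v,y_v)+|y_v|-|\tau_v| .
\]
There are three geodesic rays from $\tau_v$, one to each end of $\TT$. Along each ray $\varphi_v$ increases from $0$ to $\infty$, with slope $2$ while the ray moves toward the origin and slope $4$ while it moves away. We parametrize each ray by $t_v=\varphi_v$. The segment from $\tau_v$ to the origin is traversed by two of the rays, and every other point by one. So the three push-forwards of $dt_v/4$ add up to the length measure on $\TT$. Along each ray, $|y_v|$ is a $\frac12$-Lipschitz function of $t_v$.

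Choosing a ray in each coordinate gives $3^s$ maps $t\mapsto y$ from $[0,\infty)^s$ to $\TT^s$. The push-forwards of $4^{-s}dt$ under these maps add up to $dy$. Write $t=w\theta$ with $w=\sum_vt_v$. Then $dt=w^{s-1}dw\,d\theta$, where $d\theta$ has total mass $1/(s-1)!$.

Fix one of the maps and a direction $\theta$, and let $y(w)$ be the resulting path. We have $w=3\dist(\tau,y)+|y|-|\tau|$, so $y(w)\in U(\tau)$ exactly when $w<|y(w)|$. The function $|y(w)|$ is $\frac12$-Lipschitz and positive at $w=0$. Hence there is a unique $w_0>0$ with $|y(w_0)|=w_0$. For $w<w_0$ we have $y(w)\in U(\tau)$ and $|y(w)|\le(3w_0-w)/2$. Substituting $a=w/w_0$ and then $b=2a/(3-a)$, for which $da/a\ge\frac23\,db/b$, we get
\[
\int_0^{w_0}\frac{w^{s-1}\,dw}{|y(w)|^s}\ge\int_0^1\Big(\frac{2a}{3-a}\Big)^s\frac{da}a\ge\frac23\int_0^1b^{s-1}db=\frac2{3s}.
\]
Integrating over $\theta$ and summing over the $3^s$ maps gives \eqref{ball}.
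\end{proof}

\begin{prop}\label{cubicwindow}
If $d=3$, a window has at most $C^ns\,4^s$ elements.
\end{prop}

\begin{proof}
Index the legs of $\TT$ by the roots. For $v\in S$ and $x\in\Sigma$, choose a root $\al_v(x)$ with $\ell_v(x,\al_v(x))=\rho_v(x)$. Let $\tau_v(x)$ be the point on the corresponding leg at distance $(\rho_v(x)-15\ep_v)^+$ from the origin. Rescaling each coordinate, put $\tau(x)=(\mu_v\tau_v(x))_{v\in S}\in\TT^s$.

For distinct $x,x'\in\Sigma$, let $o_v=\min\{\rho_v(x),\rho_v(x')\}$ if $\al_v(x)=\al_v(x')$, and let $o_v=0$ otherwise. By lemma \ref{balanced}, $u_v\le\frac13\rho_v+\frac23\ep_v\log8$. By \eqref{triangle}, $\ell_v(x,x')\ge o_v-\ep_v\log2$. Since $e_v\ge0$ and $5\log2<4$,
\begin{equation}\label{three}
g_v(x,x')\le\tfrac13\big(\rho_v(x)+\rho_v(x')\big)-o_v+4\ep_v .
\end{equation}

At each archimedean place we divide $\Sigma$ into $O(1)$ parts. The elements with $\rho_v(x)\ge15$ are sorted according to $\al_v(x)$. The others are sorted into sets of chordal diameter at most $e^{-31}$. The common refinement of these partitions has at most $C^n$ classes. We claim that for distinct $x,x'$ in one class and every $v\in S$,
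\begin{equation}\label{tripodlocal}
g_v(x,x')\le\tfrac12\dist\big(\tau_v(x),\tau_v(x')\big)-\tfrac16\big(|\tau_v(x)|+|\tau_v(x')|\big)-\ep_v .
\end{equation}
For finite $v$ this is \eqref{three}. Suppose $v$ is archimedean. If both depths are at least $15$, then \eqref{tripodlocal} follows from \eqref{three}, because subtracting $15$ from both depths raises $\frac13(\rho_v(x)+\rho_v(x'))-o_v$ by $5$. If both are less than $15$, then $\tau_v(x)$ and $\tau_v(x')$ are at the origin and $g_v(x,x')\le30-31$. This proves the claim.

Summing \eqref{tripodlocal} and applying proposition \ref{gap}, we find that within a class
\[
\dist\big(\tau(x),\tau(x')\big)\ge\tfrac13\big(|\tau(x)|+|\tau(x')|\big)+2 .
\]
So $\tau$ is injective on the class, and at most one element of the class has $|\tau(x)|<1$. By \eqref{compare} we have $|\tau(x)|\le\si(x)\le|\tau(x)|+65$. Hence the other elements of the class in the window $R\le\si<2R$ satisfy $R/66\le|\tau(x)|<2R$. This range is covered by eight intervals of the form $[R',2R')$. By lemma \ref{packing}, the class meets the window in at most $1+24s\,4^s$ elements.
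\end{proof}

\section{Counting solutions}

\subsection{Proof of theorem \ref{main}}
By propositions \ref{windows} and \ref{onewindow}, every finite integral set satisfies
\[
|\Sigma|\le Csd^2(\log2sd)^2\,(Cd^4)^{1+300s/d}.
\]
Since $d\ge3$, we have $s\le d\cdot3^{s/d}\le d^{1+s/d}$. So $1+|\Sigma|\le d^{C(1+s/d)}$ for a suitable absolute constant $C$. Now apply lemma \ref{reduce}. \qed

\subsection{Proof of corollary \ref{primes}}
Let $F$ be the homogenization of $f$. Let $S$ consist of the real place and the $t$ primes dividing $\prod_{a\in A}f(a)$. The pairs $(a,1)$ with $a\in A$ give distinct solutions of \eqref{TM}. By theorem \ref{main}, $\log|A|\le C(1+(t+1)/d)\log d$, which is the stated bound. \qed

\subsection{Proof of theorem \ref{cubic}}
For $d=3$, proposition \ref{windows} gives $O(s(\log2s)^2)$ windows. By proposition \ref{cubicwindow}, each has at most $C^ns\,4^s$ elements. Now apply lemma \ref{reduce}. \qed

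\subsection{Remark}
By proposition \ref{windows}, conjecture \ref{conjEST} is equivalent to the same bound for a single window. The separation condition of lemma \ref{packing} cannot yield it. Indeed, by the Gilbert--Varshamov bound there are exponentially many words of length $s$ in three letters, any two of which differ in at least $s/3$ positions. Reading a letter as the point at distance $1$ along the corresponding leg gives an exponentially large set which satisfies the hypothesis of that lemma.

\end{document}
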